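\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ex}{\mathrm{ex}}

\title{The Bandwidth Theorem in Random Graphs at the Optimal Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Allen, B\"ottcher, Ehrenm\"uller and Taraz proved that, for $p\ge C(\log n/n)^{1/\Delta}$, asymptotically almost surely every spanning subgraph of $G(n,p)$ with minimum degree $(\frac{k-1}{k}+o(1))pn$ contains every $k$-colourable $n$-vertex graph of maximum degree $\Delta$ and bandwidth $o(n)$ in which $Cp^{-2}$ vertices lie in no triangle.

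We show that for every $\Delta\ge4$ the same conclusion holds as soon as $p\ge Cn^{-2/(\Delta+3)}$. When $k>\Delta$ this is best possible up to the value of $C$. We also observe that an extension to $p\ge Cn^{-2/(\Delta+2)}$ conjectured by these authors is false for $\Delta\ge5$.
\end{abstract}

\maketitle

\section{Introduction}

A graph has \emph{bandwidth} at most $b$ if its vertices can be labelled $1,\dots,n$ so that adjacent vertices receive labels differing by at most $b$. The bandwidth theorem of B\"ottcher, Schacht and Taraz~\cite{BST} says that minimum degree $(\frac{k-1}{k}+o(1))n$ forces every spanning $k$-colourable graph of bounded degree and sublinear bandwidth. This paper asks how sparse a random host graph can be if the theorem is to survive in it. That is, we want to know for which $p$ it is asymptotically almost surely (a.a.s.) true that all spanning subgraphs of $G(n,p)$ with minimum degree $(\frac{k-1}{k}+o(1))pn$ contain these graphs. Statements of this kind are known as \emph{local resilience} results.

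For Hamilton cycles the answer was found by Lee and Sudakov~\cite{LS}. Huang, Lee and Sudakov~\cite{HLS} treated general graphs for constant $p$. They also noticed an obstruction: deleting a small fraction of the edges at each vertex can leave $\Omega(p^{-2})$ vertices in no triangle. We therefore write $\cH(n,\Delta,k,\beta,m)$ for the family of $k$-colourable $n$-vertex graphs with maximum degree at most $\Delta$ and bandwidth at most $\beta n$ in which at least $m$ vertices lie in no triangle.

\begin{theorem}[Allen, B\"ottcher, Ehrenm\"uller and Taraz~\cite{ABET}]\label{thm:ABET}
Given $\gamma>0$, $\Delta\ge2$ and $k\ge1$, there are $\beta,C>0$ such that for $p\ge C(\log n/n)^{1/\Delta}$, a.a.s.\ every spanning subgraph $G$ of $G(n,p)$ with $\delta(G)\ge(\frac{k-1}{k}+\gamma)pn$ contains every member of $\cH(n,\Delta,k,\beta,Cp^{-2})$.
\end{theorem}

The bound on $p$ is that of the sparse blow-up lemma~\cite{blowup}, and it marks the point at which any $\Delta$ vertices have a common neighbour. The same bound appears in a variant of Theorem~\ref{thm:ABET} which restricts $G$ instead of the embedded graph~\cite{ABEST}, and in the recent resilience version of the Sauer--Spencer theorem by Allen, B\"ottcher, Kohayakawa and Neve~\cite{ABKN}. Smaller probabilities have been reached for special classes, such as graphs of small degeneracy~\cite{ABET}, cycle factors~\cite{Trujic}, and tilings which leave more vertices uncovered~\cite{NS}.

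There has been more progress on two related problems. The first is universality, where no edges are deleted. Here Ferber and Nenadov~\cite{FN} improved the exponent $1/\Delta$ to $1/(\Delta-\frac12)$. Very recently Campos, Morris, Morris and Riordan~\cite{CMMR} showed that $G(n,p)$ a.a.s.\ contains all $n$-vertex graphs of maximum degree $\Delta$ if $p\ge n^{-2/(\Delta+2)+\eps}$. The second is the Ramsey problem, where there is an adversary but the embedded graphs have only $cn$ vertices. Improving on Allen and B\"ottcher~\cite{AB}, Campos, Dahia, Marciano and Mota~\cite{CDMM} proved that here $p\ge Cn^{-2/(\Delta+2)}$ suffices. Both advances rest on a container theorem of Campos and Cheng~\cite{CC}. Neither gives spanning subgraphs in the presence of an adversary.

\subsection*{Our results}
We show that for the spanning problem with an adversary the correct exponent is a different one, namely $2/(\Delta+3)$.

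\begin{theorem}\label{thm:main}
Given $\gamma>0$, $\Delta\ge4$ and $k\ge1$, there are $\beta,C>0$ such that for
\[p\ge Cn^{-2/(\Delta+3)},\]
a.a.s.\ every spanning subgraph $G$ of $G(n,p)$ with $\delta(G)\ge(\frac{k-1}{k}+\gamma)pn$ contains every member of $\cH(n,\Delta,k,\beta,Cp^{-2})$.
\end{theorem}

This improves Theorem~\ref{thm:ABET} by a polynomial factor for every $\Delta\ge4$, and for large $\Delta$ it almost doubles the exponent. For $\Delta\le3$ we obtain nothing new, but there the exponent of Theorem~\ref{thm:ABET} cannot in general be improved.

The first part of the next proposition shows that Theorem~\ref{thm:main} is sharp up to the constant whenever $k>\Delta$ and $\gamma<1/k$. Its construction is sketched in~\cite[Section~11.2]{ABET}. The second part disproves the conjecture made in the same place. We write $K_{\Delta+1}^-$ for $K_{\Delta+1}$ minus an edge.

\begin{proposition}\label{prop:lower}
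For all $\Delta\ge3$ and $\gamma,C>0$ there is $c>0$ such that, in each of the following cases, $G(n,p)$ a.a.s.\ has a spanning subgraph of minimum degree at least $(1-\gamma)pn$ with the stated property.
\begin{enumerate}[label=\rm(\alph*)]
\item If $n^{-1/2}\ll p\le cn^{-2/(\Delta+3)}$, at least $Cp^{-2}$ vertices lie in no $K_{\Delta+1}$.
\item If $p=Cn^{-2/(\Delta+2)}$, at least $cpn$ vertices lie in no $K^-_{\Delta+1}$.
\end{enumerate}
\end{proposition}

Apart from standard tools, the proof of Theorem~\ref{thm:main} quotes the theorem of Campos and Cheng and two partitioning lemmas from~\cite{ABET}. Containers for large graphs were combined with regularity in~\cite{CDMM}. From~\cite{CMMR} we take the idea of covering the vertices at which containers give no information by bounded pieces of the graph to be embedded, using a sparse graph fixed in advance. Our main new ingredients are a counting lemma which finds such pieces at a prescribed vertex after adversarial deletions, and a version of the dense blow-up lemma which produces random lists of images.

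\subsection*{Organisation}
Section~\ref{sec:prelim} collects tools. Section~\ref{sec:overview} outlines the argument and states the main lemmas, which are proved in Sections~\ref{sec:root}--\ref{sec:conflict}. We prove Theorem~\ref{thm:main} in Section~\ref{sec:proof} and Proposition~\ref{prop:lower} in Section~\ref{sec:remarks}.

\section{Preliminaries}\label{sec:prelim}

We write $\Gamma=G(n,p)$, with vertex set $[n]$, and assume that $n$ is large. Implied constants may depend on any parameter that does not depend on $n$. For the inequalities of Chernoff, Janson and McDiarmid see~\cite{JLR}. Until the end of Section~\ref{sec:proof} we fix $\Delta\ge4$ and put
\begin{gather*}
\lambda=\tfrac{\Delta+3}2,\qquad \lambda_0=\tfrac{\Delta+2}2,\qquad q_0=n^{-1/\lambda_0},\qquad K=\Delta^3,\\
\eta=\tfrac1{100}\Delta^{-6},\qquad \omega=n^\eta,\qquad t=2/\eta,\qquad L=5/\eta .
\end{gather*}
Note that $1/\lambda_0-1/\lambda\ge1/(2\Delta^2)$, and that $p\ge n^{-1/\lambda}$ implies $p^3n\ge n^{1/7}$.

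We let $e_G(A,B)$ count the pairs $(a,b)\in A\times B$ with $ab\in E(G)$, and $e_G(A)$ the edges inside $A$. We write $N_G(v,A)=N_G(v)\cap A$ and $\deg_G(v,A)=|N_G(v,A)|$. The vertices at distance exactly two, and at most two, from $x$ form the sets $N^2(x)$ and $N^{\le2}(x)$. In a graph with a \emph{root} $x$, the neighbours of $x$ are \emph{inner} and all other vertices except $x$ are \emph{outer}. The \emph{type} of an edge not containing $x$ is its number of outer ends.

\subsection*{Dense pairs}
A pair $(A,B)$ is \emph{$(\eps,\rho)$-dense} in $G$ if $e_G(A',B')\ge\rho|A'||B'|$ for all $A'\subseteq A$ and $B'\subseteq B$ of relative size at least $\eps$. Subsets of relative size at least $c$ then form an $(\eps/c,\rho)$-dense pair. Moreover, if $B'\subseteq B$ has relative size at least $\eps$, then fewer than $\eps|A|$ vertices of $A$ have less than $\rho|B'|$ neighbours in $B'$.

Embedding vertices one at a time gives the \emph{dense counting lemma}. For every graph $F$ and $d>0$ there are $\eps,\kappa>0$ such that, if disjoint sets $U_a$ with $a\in V(F)$ form $(\eps,d)$-dense pairs along the edges of $F$, then at least $\kappa\prod_a|U_a|$ embeddings of $F$ send each $a$ into $U_a$.

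\begin{lemma}\label{lem:subpair}
For all $k,d,\eps>0$ there is $\zeta>0$ such that the following holds for sufficiently large sets $A,P_1,\dots,P_k$ in a graph. Suppose that, for each $j$, all subsets $A'\subseteq A$ and $P'\subseteq P_j$ of relative size at least $\zeta$ satisfy $e(A',P')\le5p|A'||P'|$, and every vertex of $A$ has at least $dp|P_j|$ neighbours in $P_j$. Then there are $S\subseteq A$ and $T_j\subseteq P_j$ of relative size at least $\zeta$ such that each $(S,T_j)$ is $(\eps,dp/2)$-dense.
\end{lemma}

\begin{proof}
We may assume $\eps\le1/4$. If a pair of density $\rho\ge dp$ is not $(\eps,dp/2)$-dense, then by averaging it has subsets of relative size $\eps$, rounded up, with density below $\rho/2$. One of the other three pairs formed by these subsets and their complements has density at least $(1+\eps^2/2)\rho$. We pass to that pair and repeat. As densities do not exceed $5p$, the process stops with sets of relative size at least some $\zeta_1(\eps,d)>0$.

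Apply this for $j=1,\dots,k$ in turn, each time replacing $A$ by the subset found, with the parameters $\eps_j=\eps\prod_{j'>j}\zeta_1(\eps_{j'},d)$.
\end{proof}

\subsection*{Random graphs}
A sum $X$ of independent indicator variables satisfies $\Ex e^X\le e^{2\Ex X}$, so
\begin{equation}\label{eq:tail}
\Pr(X\ge2\Ex X+z)\le e^{-z}.
\end{equation}
It follows that $\Gamma$ has few edges in any graph with a short description.

\begin{lemma}\label{lem:words}
Let $\Phi$ be a map, chosen before $\Gamma$, from nonempty words over $\{0,\dots,n\}$ to graphs on $[n]$. A.a.s.\ every word $w$ satisfies $e(\Gamma\cap\Phi(w))\le2p\,e(\Phi(w))+3|w|\log n$.
\end{lemma}

\begin{proof}
By \eqref{eq:tail} the failure probability is at most $\sum_{\ell\ge1}(n+1)^\ell n^{-3\ell}=o(1)$.
\end{proof}

By this lemma and Chernoff's inequality, for $p\ge n^{-1/\lambda}$ we may and do always assume that $\Gamma$ has degrees at most $2pn$ and codegrees at most $2p^2n$, and that $e_\Gamma(A,B)\le5p|A||B|$ whenever $|A|,|B|\ge p^{-1}\log^2n$. We also need the following standard upper bound on extension counts.

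\begin{lemma}\label{lem:ext}
Let $J$ be a fixed graph and $S\subseteq V(J)$. Fix an injection $S\to[n]$ and sets $U_a\subseteq[n]$ for $a\notin S$. Let $X$ count the injective extensions to $V(J)$ which send each $a\notin S$ into $U_a$ and each edge not inside $S$ to an edge of $\Gamma$. For $S'\supseteq S$ put $\ex(S')=p^{e(J)-e_J(S')}\prod_{a\notin S'}|U_a|$. For every constant $c$, with probability at least $1-n^{-c}$ we have
\[X\le3\,\ex(S)+(\log n)^{O(1)}\max_{S'\supsetneq S}\ex(S').\]
\end{lemma}

\begin{proof}
Let $\ell=\lceil c\log n\rceil$ and choose $\ell$ extensions in turn. For each, let $S'$ consist of $S$ and the vertices whose images were used before. Every edge not inside $S'$ is mapped to a new pair. Hence $\Ex X^\ell\le M^\ell$, where $M=\sum_{S'\supseteq S}(\ell v(J))^{|S'\setminus S|}\ex(S')$. Markov's inequality gives $\Pr(X>eM)\le e^{-\ell}$.
\end{proof}

The exponent $1/\lambda$ appears in part (c) of the following lemma.

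\begin{lemma}\label{lem:edges}
Let $J$ have $v\ge2$ vertices, $e$ edges, maximum degree at most $\Delta$, a root, and $b$ outer vertices.
\begin{enumerate}[label=\rm(\alph*)]
\item We have $e-1\le\lambda_0(v-2)$.
\item If $b\ge1$, then $e\le\lambda_0(v-2)$.
\item If $b\ge2$, then $e-1\le\lambda(v-3)$, with strict inequality if $b\ge3$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $v\le\Delta+1$, all three parts follow from $2e\le v(v-1)-2b$ and the identities $v(v-1)-2=(v-2)(v+1)$ and $v(v-1)-6=(v-3)(v+2)$. If $v\ge\Delta+2$, then $2e\le\Delta v\le(\Delta+2)(v-2)$, giving (a) and (b). If $v=\Delta+2$, the root has degree $\Delta+1-b$, so $2e-2\le(\Delta+3)(\Delta-1)-(b-2)$. If $v\ge\Delta+3$, then $2e\le\Delta v\le(\Delta+3)(v-3)$.
\end{proof}

\begin{corollary}\label{cor:marginals}
If $p\ge\omega^{-25}n^{-1/\lambda}$, then a.a.s.\ the following holds for every rooted graph $B$ with $v(B)\le K$ and $\Delta(B)\le\Delta$. Prescribe the image of the root, and in addition those of one other vertex, of one outer vertex, or of two outer vertices. Then the number of embeddings of $B$ into $\Gamma$ is at most $\sqrt\omega\,n^{v(B)-1}p^{e(B)}$ times, respectively,
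\[\frac1{pn},\qquad\frac1n,\qquad\frac1{q_0n^2}.\]
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:ext} it suffices to bound $n^{v(J)-1}p^{e(J)}$ from below for all $J\subseteq B$ containing the prescribed vertices. As $p\ge q_0$, Lemma~\ref{lem:edges}(a) and (b) give the bounds $pn$ and $n$. Part (c) gives $\omega^{-25e(J)}n^{2-1/\lambda}\ge q_0n^2$.
\end{proof}

\subsection*{Containers}
A family $\cY$ of nonempty sets \emph{covers} a hypergraph if every hyperedge contains a member of $\cY$. The following is Theorem~1.1 of the preprint~\cite{CC}, with the size of hyperedges bounded by $N$.

\begin{theorem}[Campos and Cheng]\label{thm:CC}
Let $\mathcal F$ be a hypergraph on $N$ vertices and let $0<q<\delta<1/2$. To each independent set $A$ of $\mathcal F$ one can assign a fingerprint $S\subseteq A$ with $|S|\le2^8qN(\log N)^2/\delta$, and a container $X\supseteq A$ depending only on $S$, such that $\mathcal F[X]$ has a cover $\cY$ with $\sum_{Y\in\cY}q^{|Y|}\le\delta q|X|$.
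\end{theorem}

For cliques we cannot afford logarithms, and use the original container theorem~\cite{BMS,ST}. It gives, for each $\delta>0$, a constant $C_1$ with the following property. Every $K_\Delta$-free graph on a given set of $N\ge C_1$ vertices has a subgraph $F$ with at most $C_1N^{2-2/(\Delta+1)}$ edges, and lies in a graph which depends only on $F$ and has at most $\delta N^\Delta$ copies of $K_\Delta$. The next lemma is a standard consequence.

\begin{lemma}\label{lem:clique}
For each $d>0$ there is $\eps>0$ such that for each $c>0$ there is $C$ for which a.a.s.\ the following holds if $p\ge Cn^{-1/\lambda}$. If $G\subseteq\Gamma$, and $S_1,\dots,S_\Delta$ are disjoint sets of sizes between $cpn$ and $2pn$ which are pairwise $(\eps,dp)$-dense in $G$, then $G[\bigcup_iS_i]$ contains $K_\Delta$.
\end{lemma}

\begin{proof}
Take $\eps$ and $\kappa$ from the dense counting lemma for $K_\Delta$ and $d/3$, and let $\delta<\kappa(c/2\Delta)^\Delta$. Put $S=\bigcup_iS_i$ and $N=|S|$. Suppose $G[S]$ is $K_\Delta$-free, with fingerprint $F$ and container $D$. Some pair $(S_i,S_j)$ is not $(\eps,d/3)$-dense in $D$. So there are disjoint $A,A'\subseteq S$ of size at least $\eps cpn$ with
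\[e_D(A,A')<\tfrac d3|A||A'|\qquad\text{and}\qquad e_{\Gamma\cap D}(A,A')\ge dp|A||A'|.\]
For fixed $S,F,A,A'$, by \eqref{eq:tail} the probability that this happens and $F\subseteq\Gamma$ is at most $(ep)^{e(F)}e^{-c'pN^2}$, where $c'>0$ does not depend on $C$.

Since $N\ge cpn$ we have $e(F)\le\theta pN^2$, where $\theta\to0$ as $C\to\infty$. Thus $\sum_F(ep)^{e(F)}\le N^2(e^2/\theta)^{\theta pN^2}\le e^{c'pN^2/2}$ for large $C$. For each $N$ there are at most $(3n)^N=e^{o(pN^2)}$ choices of $S,A,A'$, and the union bound completes the proof.
\end{proof}

\section{Proof overview and main lemmas}\label{sec:overview}

\subsection{Proof overview}
Suppose that $G$ does not contain $H$. As in~\cite{ABET}, we partition $G$ into clusters and $O(p^{-2})$ exceptional vertices, and assign the vertices of $H$ to the clusters. We then use Theorem~\ref{thm:CC} to construct a dense graph $D\supseteq G$ with the following property. For every sufficiently sparse $G_0\subseteq G$ there is a family $\cY$ of small weight such that each copy of $H$ in $D$ contains a member of $\cY$ outside $G_0$. We reach a contradiction by finding a copy that does not.

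A fingerprint is much larger than a neighbourhood in $\Gamma$. As a result there is a set $U$ of $n^{1-\Omega(1)}$ vertices at which we have no control over $D$ or $\cY$. We cover these by \emph{gadgets}, which are embeddings of bounded pieces of $H$ into $G_0$. Since $U$ depends on $G_0$, the graph $G_0$ has to provide gadgets at every vertex. The rooted counting lemma supplies them, and the root lemma says which vertices of $H$ can serve as their roots.

The rest of $H$ is embedded into $D$. We give each vertex of $H$ a random list of images, and each vertex of $U$ a few random gadgets. Any member of $\cY$ that could be formed from these options is a conflict. We discard the options in a maximal family of disjoint conflicts. Each vertex loses only boundedly many options, and an embedding can be selected from those that remain.

\subsection{Main lemmas}
A \emph{frame} is a graph $R$ on $I=[r]\times[k]$ with $\delta(R)>(k-1)r$ in which $(\ell,c)$ and $(\ell',c')$ are adjacent whenever $|\ell-\ell'|\le1$ and $c\ne c'$. The set $\{\ell\}\times[k]$ is \emph{row} $\ell$, and $i\sim j$ means that $i$ and $j$ are distinct elements of one row. Given a homomorphism $f\colon H\to R$, an edge of $H$ is \emph{crossing} if its ends are mapped to different rows.

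The first two lemmas are Lemmas~26 and~27 of~\cite{ABET}, with the constants renamed and the conclusions we do not need omitted. The second requires each row to have a common neighbour, which holds in every frame.

\begin{lemma}[Lemma for $G$ \cite{ABET}]\label{lem:G}
For all $\gamma>0$ and $k\ge2$ there is $0<d\le\gamma/8$ such that for all sufficiently small $\eps>0$ there are $r_1$ and $C_0$ for which a.a.s.\ the following holds if $p\ge C_0(\log n/n)^{1/2}$. For every spanning $G\subseteq\Gamma$ with $\delta(G)\ge(\frac{k-1}k+\gamma)pn$ there are $r\le r_1$, a frame $R$ on $I=[r]\times[k]$, and a partition of $[n]$ into sets $V_0$ and $V_i$, $i\in I$, with the following properties.
\begin{enumerate}[label=\rm(G\arabic*)]
\item\label{G1} We have $|V_0|\le C_0p^{-2}$ and $\frac n{4kr}\le|V_i|\le\frac{4n}{kr}$, and sizes within a row differ by at most one.
\item\label{G2} For $ij\in E(R)$, the pair $(V_i,V_j)$ is $(\eps,2dp)$-dense in $G$. For $i\sim j$ and $v\in V_i$ we have $\deg_G(v,V_j)\ge2dp|V_j|$.
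\item\label{G3} For $v\notin V_0$ and $ij\in E(R)$, the pairs $(N_\Gamma(v,V_i),V_j)$ and $(N_\Gamma(v,V_i),N_\Gamma(v,V_j))$ are $(\eps,2dp)$-dense in $G$.
\item\label{G4} For $v\notin V_0$ and $i\in I$ we have $\deg_\Gamma(v,V_i)=(1\pm\eps)p|V_i|$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Lemma for $H$ \cite{ABET}]\label{lem:H}
For all $k,r,\xi>0$ the following holds if $\beta>0$ is sufficiently small. Let $R$ be a frame on $I=[r]\times[k]$. Let $m_i$, $i\in I$, be integers between $\frac n{10kr}$ and $\frac{10n}{kr}$ which sum to $n$ and differ by at most one within each row. Let $H$ be an $n$-vertex graph with $\Delta(H)\le\Delta$, a proper colouring $\sigma\colon V(H)\to[k]$ and a labelling of bandwidth at most $\beta n$. Then there is a homomorphism $f\colon H\to R$ with at most $\xi n$ crossing edges such that $|f^{-1}(i)|=m_i\pm\xi n$ for all $i$, and $f(x)=(1,\sigma(x))$ for the first $\sqrt\beta n$ vertices $x$.
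\end{lemma}

We next describe the possible roots of gadgets. Let $x$ be a root of $H$ and $S\subseteq N(x)\cup N^2(x)$. If $S$ has $a$ inner and $b$ outer vertices and spans $e_i$ edges of type $i$, put
\[\Psi_s(S)=(a-1)(\lambda-1)+(b-1)(\lambda-s)-se_0-(e_1-1)-(2-s)e_2 .\]

\begin{definition}
The vertex $x$ is \emph{admissible} if it lies in no $K_{\Delta+1}$ and there is $s\in[1,2]$ such that $\Psi_s(S)>0$ for all such $S$ with $a,b\ge1$ and $a+b\ge3$. A set $B\subseteq V(H)$ is \emph{closed} if $e_H(S)+e_H(S,B)\le\lambda_0|S|$ for every $S\subseteq V(H)\setminus B$.
\end{definition}

Closed sets play the same role as the root sets of~\cite{AB} and the sets without hard extensions of~\cite{CMMR}.

\begin{lemma}[Root lemma]\label{lem:root}
Let $\Delta(H)\le\Delta$ and $x\in V(H)$.
\begin{enumerate}[label=\rm(\alph*)]
\item If $x$ lies in no triangle, then it is admissible.
\item Some vertex within distance four of $x$ is admissible or lies in a $K_{\Delta+1}$.
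\item There is a closed set $B\supseteq N^{\le2}(x)$ such that $|B|\le K$ and $H[B]$ is connected.
\end{enumerate}
\end{lemma}

\begin{lemma}[Rooted counting lemma]\label{lem:count}
For each $d>0$ there are $\eps,\kappa>0$ such that for each $c>0$, a.a.s.\ the following holds if $p\ge n^{-1/\lambda}$. Let $B$ be a graph with $v(B)\le K$, $\Delta(B)\le\Delta$ and an admissible root $x$, and put $F=B-x$. Let $G\subseteq\Gamma$ and $u\in[n]$. Let $U_a$, $a\in V(F)$, be disjoint subsets of $[n]\setminus\{u\}$ such that $U_a\subseteq N_\Gamma(u)$ and $|U_a|\ge cpn$ for inner $a$, and $|U_a|\ge cn$ for outer $a$. If $(U_a,U_b)$ is $(\eps,dp)$-dense in $G$ for every $ab\in E(F)$, then at least $\kappa p^{e(F)}\prod_a|U_a|$ embeddings of $F$ into $G$ send each $a$ into $U_a$.
\end{lemma}

\begin{lemma}[Model lemma]\label{lem:model}
Let $q=2\omega^4q_0$ and $p\ge n^{-1/\lambda}$. A.a.s., whenever $G\subseteq\Gamma$ contains no copy of some $n$-vertex graph $H$ with $\Delta(H)\le\Delta$, there is a graph $D\supseteq G$ on $[n]$ with the following properties.
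\begin{enumerate}[label=\rm(D\arabic*)]
\item\label{D1} For all disjoint $A,A'$ we have $e_G(A,A')\le2p\,e_D(A,A')+\omega^{-9}pn^2$.
\item\label{D2} For every $G_0\subseteq G$ with $e(G_0)\le\omega^{-24}pn^2$ there is a family $\cY$ of nonempty subsets of $E(K_n)$, with $\sum_{Y\in\cY}q^{|Y|}\le\omega^{-14}qn^2$, such that each copy of $H$ in $D$ contains some $Y\in\cY$ disjoint from $E(G_0)$.
\end{enumerate}
\end{lemma}

In the next lemma a set $\cL\subseteq V(H)\times V(D)$ is viewed as a bipartite graph, and $\{v:(x,v)\in\cL\}$ is the \emph{list} of $x$.

\begin{lemma}[List lemma]\label{lem:list}
For all $k\ge2$ and $0<d<1$ there are $\alpha>0$ and $0<\mu<1/10$ such that for each $\zeta>0$ there is $\eps>0$ such that for each $r$ there is $\xi>0$ for which the following holds.

Let $R$ be a frame on $I=[r]\times[k]$. Let $D$ be a graph with at most $n$ vertices, partitioned into sets $V_i$, $i\in I$, with $\frac n{5kr}\le|V_i|\le\frac{4n}{kr}$, such that $(V_i,V_j)$ is $(\eps,d)$-dense for $ij\in E(R)$. Let each $V_i$ be partitioned into $P_i,Q_i,Z_i$, where $Q_i$ and $Z_i$ have relative size between $\mu/2$ and $2\mu$. Say that a vertex $v$ \emph{fits} $i$ if $\deg_D(v,P_j)\ge d|P_j|$ and $\deg_D(v,Q_j)\ge d|Q_j|$ for all $j\sim i$, and suppose that every vertex of $V_i$ fits $i$.

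Let $H$ be an $n$-vertex graph with $\Delta(H)\le\Delta$, and let $f\colon H\to R$ be a homomorphism with at most $\xi n$ crossing edges and $|f^{-1}(i)|=|V_i|\pm\xi n$ for all $i$. Let $W\subseteq V(H)$ with $|W|\le\xi n$, and for $y\in W$ let $T_y\subseteq V_{f(y)}$ have relative size at least $\zeta$.

Then there is a random set $\cL\subseteq V(H)\times V(D)$ with the following properties.
\begin{enumerate}[label=\rm(L\arabic*)]
\item\label{L1} Any $m$ given pairs all lie in $\cL$ with probability at most $(\log^2n/n)^m$.
\item\label{L2} If $xy\in E(H)$ and $(x,v),(y,w)\in\cL$, then $vw\in E(D)$.
\item\label{L3} For $y\in W$, the lists of the neighbours of $y$ contain at most $\Delta(t+4)$ vertices in total, and these vertices have at least $\alpha|T_y|$ common $D$-neighbours in $T_y$.
\item\label{L4} A.a.s.\ the following holds. Let $\cK\subseteq\cL$ have at most $\xi n$ pairs and maximum degree at most $t$. Let $W'\subseteq W$ and $P'\subseteq\bigcup_iP_i$ satisfy $n-|W'|=v(D)-|P'|$. Then $\cL\setminus\cK$ contains a perfect matching between $V(H)\setminus W'$ and $V(D)\setminus P'$.
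\end{enumerate}
\end{lemma}

For the last lemma, let $H$ have $n$ vertices and $\Delta(H)\le\Delta$. Let $B_u$, $u\in U$, be nonempty closed sets of size at most $K$, pairwise at distance at least $L$. The \emph{rim} of $B_u$ consists of its vertices that have a neighbour outside $B_u$.

A \emph{point option} is a map $\{x\}\to[n]$ with $x\in V(H)$, and has weight $\omega/n$. For each $u$ we are also given a family of injections $B_u\to[n]$ with nonnegative weights, called \emph{gadget options}. We assume the following for each $u$.
\begin{enumerate}[label=\rm(W)]
\item\label{W} The gadget options with a prescribed image for one rim vertex have total weight at most $\omega/n$. Those with prescribed images for two rim vertices have total weight at most $\omega/(q_0n^2)$.
\end{enumerate}
The domains of options are called \emph{sites}; there are at most $2n$ of them.

For nonempty $Y\subseteq E(K_n)$, let $V(Y)$ be the set of ends of its edges. A \emph{$Y$-conflict} is a set of options with disjoint domains and disjoint images such that each image meets $V(Y)$, and each edge of $Y$ is the image of an edge of $H$ joining two different domains. Its weight is the product of the weights of its options.

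\begin{lemma}[Conflict lemma]\label{lem:conflict}
The $Y$-conflicts using any given site have total weight at most $(\omega^4q_0)^{|Y|}/(q_0n^2)$.
\end{lemma}

\section{The root lemma}\label{sec:root}

\begin{proof}[Proof of Lemma~\ref{lem:root}]
As a function of $s$, the quantity $\Psi_s(S)$ is linear with slope $e_2-e_0-(b-1)$. To prove admissibility it is therefore enough to find $s<2$ such that each relevant $S$ has $\Psi_s(S)\ge0$, with positive slope in case of equality.

(a) Here $e_0=0$, and we take $s=3/2$. We have $e_1\le a(\Delta-1)$, $e_1\le ab$ and $e_1+2e_2\le\Delta b$. Adding these with coefficients $\frac12,\frac14,\frac14$ gives
\[\Psi_{3/2}(S)\ge(\Delta-a)\big(\tfrac b4-1\big)+\tfrac12 .\]
This is positive if $b\ge4$, and also if $b=3$ and $a\ge\Delta-1$. From $e_1\le ab$ and $e_2\le\binom b2$ we get
\[\Psi_{3/2}(S)\ge(a-1)\big(\tfrac{\Delta+1}2-b\big)+(b-1)\big(\tfrac\Delta2-1-\tfrac b4\big).\]
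This is positive in all remaining cases except $(\Delta,a,b)=(4,2,3)$, where it is zero. There equality requires $e_2=3$, and then the slope is $1$.

(b) Put $\partial S=\Delta|S|-2e_H(S)$. This is the number of edges leaving $S$ once pendant edges have been attached to make all degrees in $H$ equal to $\Delta$. Hence
\begin{equation}\label{eq:cut}
\partial S\ge|S|(\Delta+1-|S|)\qquad\text{and}\qquad\partial(F\setminus S)+\partial(S\setminus F)\le\partial F+\partial S
\end{equation}
for all sets $F$ and $S$. Call $S$ \emph{tight} if $|S|\ge3$ and $|S|+\partial S\le2\Delta$. By \eqref{eq:cut}, a tight set either spans $K_\Delta$, or is \emph{large}, meaning that $|S|\ge\Delta+1$ and so $\partial S\le\Delta-1$.

Call a vertex $y$ \emph{good} if every tight subset of $N(y)\cup N^2(y)$ spans a $K_\Delta$ with at most one vertex in $N(y)$. Good vertices are admissible. Indeed, they lie in no $K_{\Delta+1}$, we have $2\Psi_1(S)=|S|+\partial S-2\Delta$, and a $K_\Delta$ with $a=1$ has $\Psi_1=0$ and slope $\binom{\Delta-2}2>0$.

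We claim that every large tight set contains a vertex which is good or lies in a $K_{\Delta+1}$. Let $F$ be an inclusion-minimal large tight set. Since $\partial F<|F|$, some $y\in F$ has $\Delta$ neighbours in $F$. Let $S\subseteq N(y)\cup N^2(y)$ be tight. Each vertex of $S\setminus F$ has a neighbour in $F$, so $|F\cup S|\le|F|+\partial F\le2\Delta$. Thus $T=F\setminus S$ and $S\setminus F$ each have at most $\Delta$ vertices. A nonempty set of this size has $\partial\ge\Delta$, whereas $\partial F+\partial S<2\Delta$. As $y\in T$, it follows from \eqref{eq:cut} that $S\subseteq F$. By minimality $S$ spans $K_\Delta$.

Now $\partial T\le\partial F+\partial S\le3\Delta-|F|=2\Delta-|T|$, so either $T$ spans $K_\Delta$ or $|T|\le2$. In the first case $y$ has at most one neighbour in $S$. In the second it has at least $\Delta-1$, so $S\cup\{y\}$ is large and tight. It therefore equals $F$, and spans $K_{\Delta+1}$ by the choice of $y$. This proves the claim.

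We may now assume that no large tight set lies within distance four of $x$. If $x$ is not good, then $N^{\le2}(x)$ contains a set $F$ spanning $K_\Delta$. Let $y\in F$, and let $S\subseteq N(y)\cup N^2(y)$ be tight, so that $S$ spans $K_\Delta$. If $S$ met $F$, the degree of a common vertex would force $|F\cup S|=\Delta+1$, and $F\cup S$ would be large and tight. So $S$ is disjoint from $F$ and contains at most one neighbour of $y$. Thus $y$ is good.

(c) Choose $B\supseteq N^{\le2}(x)$ minimising $\lambda_0|B|-e_H(B)$. Then $B$ is closed. The quantity minimised is additive over components and is at least the number of vertices. So $H[B]$ is connected and $|B|\le\lambda_0(\Delta^2+1)\le K$.
\end{proof}

\section{The rooted counting lemma}\label{sec:count}

We start with dense pairs and replace them by sparse pairs one at a time, as in~\cite{CGSS}. In each step we approximate an extension count by a function with a short description, in the spirit of the transference method of Conlon and Gowers~\cite{CG}. The difficulty is that pairs of types $0$, $1$ and $2$ contain about $p^3n^2$, $p^2n^2$ and $pn^2$ edges, and a description must be shorter than the pair currently being replaced. We achieve this by sampling both vertices and edges, at rates which depend on the type.

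\begin{proof}[Proof of Lemma~\ref{lem:count}]
There are finitely many choices of $(B,x)$, so we fix one. Let $s$ witness that $x$ is admissible, and let $0<\tau\le1/7$ be sufficiently small. Take $\eps$ and $\kappa_0$ from the dense counting lemma for $F$ and $d/3$, and put $\kappa_j=d\eps^2\kappa_{j-1}/16$. We assume that $\Gamma$ satisfies Lemma~\ref{lem:ext} for all subgraphs of $B$ and all partial injections, with unrestricted images, and Lemma~\ref{lem:words} for the encoding described below.

List the edges of $F$ as $f_1,\dots,f_h$ in nondecreasing order of type. A \emph{$j$-system} consists of bipartite graphs $G_1,\dots,G_h$, where $G_i$ joins the two sets belonging to the ends of $f_i$. For $i\le j$ we require $G_i$ to be an $(\eps,dp)$-dense subgraph of $\Gamma$, and put $p_i=p$. For $i>j$ we allow any $(\eps,d/3)$-dense graph, and put $p_i=1$. Let $\psi(a)\in U_a$ be independent and uniform. We prove by induction on $j$ that every $j$-system satisfies
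\[\Lambda:=\Ex_\psi\prod_i\frac{\mathbf 1[\psi(f_i)\in G_i]}{p_i}\ge\kappa_j .\]
The case $j=0$ is the dense counting lemma, and the case $j=h$ is our goal.

Consider a $j$-system with $j\ge1$. Write $f_j=yz$, where $z$ is the outer end if $f_j$ has type $1$. Let $\phi(v,w)$ be the conditional expectation of the product over $i\ne j$, given $\psi(y)=v$ and $\psi(z)=w$. The graph of pairs with $\phi\le\kappa_{j-1}/2$ is not $(\eps,d/3)$-dense, as otherwise it could replace $G_j$ to give a $(j-1)$-system with $\Lambda<\kappa_{j-1}$. So there are $A\subseteq U_y$ and $A'\subseteq U_z$ of relative size at least $\eps$ with
\begin{equation}\label{eq:level}
\big|\{(v,w)\in A\times A':\phi(v,w)\le\kappa_{j-1}/2\}\big|<\tfrac d3|A||A'|.
\end{equation}

\emph{Sampling rates.} Let $n_a=pn$ for inner $a$ and $n_a=n$ for outer $a$. We define $1\le m_a\le n_a$ for $a\in V(F)$, and $q_i\le p_i$ for $i\ne j$. For inner $a$ we always take $m_a=pn$.
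\begin{itemize}
\item If $f_j$ has type $0$, then $m_a=1$ for outer $a$. Edges of type $0$ get $q_i=pn^{-\tau}$, and all others get $q_i=1$.
\item If $f_j$ has type $1$, then $m_a=p^sn$ for $a\in N^2(x)$, and $m_a=1$ for the other outer vertices. Edges inside $N(x)\cup N^2(x)$ of types $0,1,2$ get $q_i=p^sn^{-\tau}$, $pn^{-\tau}$, $p^{2-s}n^{-\tau}$ respectively, and all others get $q_i=1$.
\item If $f_j$ has type $2$, then $m_a=n$ for outer $a$. Edges of type $2$ get $q_i=pn^{-\tau}$, and all others get $q_i=\min(p,n^{-\tau})$.
\end{itemize}
In each case $m_y=n_y$. Put $M=pm_ym_z$. Using $p^3n\ge n^{1/7}$ one checks directly that
\begin{equation}\label{eq:short}
m_a\le n^{-\tau}M\ \text{ for all }a,\qquad q_im_am_b\le n^{-\tau}M\ \text{ for all }f_i=ab\text{ with }i\ne j.
\end{equation}
We claim also that, whenever $\{y,z\}\subseteq S\subseteq V(F)$,
\begin{equation}\label{eq:many}
\prod_{a\in S\setminus\{y,z\}}m_a\prod_{f_i\subseteq S,\ i\ne j}q_i\ge1.
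\end{equation}
The left side is nondecreasing in $p$, so we may take $n=p^{-\lambda}$. Apart from the factors $n^{-\tau}$, it is then a power of $1/p$. As $\tau$ is small, we need the exponent to be nonnegative, and positive whenever a factor $n^{-\tau}$ is present.

For type $0$, let $S$ have $a$ inner vertices, spanning $e_0$ edges. If $a=2$ the product is $1$. Otherwise the exponent is $(a-2)\frac{\Delta+1}2-(e_0-1)$, which is positive because these vertices do not form $K_\Delta$. For type $1$, let $S'=S\cap N^{\le2}(x)$. If $S'=\{y,z\}$ the product is $1$, and otherwise the exponent is $\Psi_s(S')>0$. For type $2$, the exponent is $\lambda(v(J)-3)-(e(J)-1)$, where $J=B[S\cup\{x\}]$. A factor $n^{-\tau}$ requires three outer vertices, so Lemma~\ref{lem:edges}(c) gives what we need. This proves \eqref{eq:many}.

\emph{The approximation.} Independently retain each vertex of $U_a$, for $a\ne y,z$, with probability $m_a/n_a$, and each edge of $G_i$, for $i\ne j$, with probability $q_i/p_i$. For $S\supseteq\{y,z\}$ put
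\[\nu(S)=\prod_an_a\prod_ip_i,\qquad\sigma(S)=\prod_a\frac{m_a}{n_a}\prod_i\frac{q_i}{p_i},\]
with the same ranges as in \eqref{eq:many}. Then $\sigma$ is nonincreasing and $\nu(S)\sigma(S)\ge1$. Write $\nu=\nu(V(F))$. The value $\phi(v,w)$ is a sum over the copies of $F-f_j$ through $(v,w)$, each contributing the same amount $\Theta(1/\nu)$. Let $\tilde\phi(v,w)$ be the sum over the retained copies, divided by $\sigma(V(F))$. Thus $\Ex\tilde\phi=\phi$.

Apply Lemma~\ref{lem:ext} to the graph on $V(B)$ formed by $f_1,\dots,f_{j-1}$ and the edges at $x$, with $x$ mapped to $u$. It shows that the number of copies with a given restriction to $S$ is at most
\[n^{o(1)}\max_{S'\supseteq S}\nu/\nu(S')\le n^{o(1)}\nu\,\sigma(S).\]
So at most $n^{o(1)}\nu^2\sigma(S)$ pairs of copies through $(v,w)$ agree exactly on $S$. Such a pair is retained with probability $\sigma(V(F))^2/\sigma(S)$. Hence $\Ex\tilde\phi(v,w)^2\le n^{o(1)}$.

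Let $\bar\phi$ be the average of $\lceil n^{\tau/2}\rceil$ independent samples of $\tilde\phi$. Then each $\bar\phi(v,w)$ has mean $\phi(v,w)$ and variance $o(1)$. Let $E$ be the set of pairs in $A\times A'$ with $\bar\phi\le\kappa_{j-1}/4$. By \eqref{eq:level} and Chebyshev's inequality,
\[\Ex|E|\le(\tfrac d3+o(1))|A||A'|.\]

\emph{The encoding.} Let $A''$ contain each vertex of $A'$ independently with probability $m_z/n_z$. The graph $E\cap(A\times A'')$ is determined, by a rule not involving $\Gamma$, from the following data: $j$; the numbers $|U_a|$; the sets $A$ and $A''$; and, for each sample, the retained vertices and those retained edges whose ends are retained or lie in $A\cup A''$. For $f_i=ab$ we have $e(G_i)=O(p_in_an_b)$. So by \eqref{eq:short} these data form a word of expected length $O(n^{-\tau/2}M)$.

Apply Lemma~\ref{lem:words} to this word, take expectations, and divide by $m_z/n_z$. This gives
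\[\Ex|E\cap E(G_j)|\le2p\,\Ex|E|+o(pn_yn_z)\le(\tfrac{2d}3+o(1))p|A||A'|.\]
Since $G_j$ has at least $dp|A||A'|$ edges between $A$ and $A'$, we obtain
\[p|U_y||U_z|\,\Lambda=\Ex\sum_{vw\in G_j}\bar\phi(v,w)\ge\frac{\kappa_{j-1}}4\cdot\frac d4\,p|A||A'|.\]
Thus $\Lambda\ge\kappa_j$, as required.
\end{proof}

\section{The model lemma}\label{sec:model}

\begin{proof}[Proof of Lemma~\ref{lem:model}]
Put $\delta=\omega^{-14}$. For all graphs $H$ and $G_0$ on $[n]$, consider the hypergraph on $E(K_n)$ whose hyperedges are the sets $E(H')\setminus E(G_0)$, where $H'$ is a copy of $H$. Before exposing $\Gamma$, apply Theorem~\ref{thm:CC} to each of these hypergraphs. The fingerprints have size at most $\omega^{19}q_0n^2\le\omega^{-24}pn^2$.

Suppose that $G$ does not contain $H$. For every $G_0\subseteq G$ the set $E(G)$ is independent in the corresponding hypergraph, and so has a container $X(G_0)$. Start with $D=K_n$. As long as some $G_0\subseteq G$ with $e(G_0)\le\omega^{-24}pn^2$ satisfies $|E(D)\setminus X(G_0)|>\delta n^2/2$, replace $E(D)$ by $E(D)\cap X(G_0)$. This stops after at most $1/\delta$ steps, and $G\subseteq D$.

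For \ref{D2}, take the cover belonging to $X(G_0)$ and add the edges of $E(D)\setminus X(G_0)$ as singletons. For \ref{D1}, note that $D[A,A']$ is determined by $H$, $A$, $A'$, and at most $1/\delta$ graphs $G_0$ with their fingerprints. These form a word of length $O(\omega^{-10}pn^2)$, so Lemma~\ref{lem:words} applies.
\end{proof}

\section{The list lemma}\label{sec:list}

We adapt the random greedy algorithm with buffer vertices of Koml\'os, S\'ark\"ozy and Szemer\'edi~\cite{KSS}. A bound like \ref{L1} for a single random embedding was obtained by Nenadov and Pham~\cite{NP}. The additional feature here is the robustness in \ref{L4}.

\begin{proof}[Proof of Lemma~\ref{lem:list}]
Put $h=\Delta(t+4)+1$, $\alpha=d^h$, $\mu=\alpha/(10^4k\Delta^3)$ and $\theta=\mu(\alpha/4)^h$. Choose $\rho$ small in terms of these, then $\eps$ small in terms of $\rho$ and $\zeta$, and finally $\xi$ small in terms of $\rho$ and $r$.

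For each $i$ choose a set $X_i\subseteq f^{-1}(i)$ of $\lceil6\mu|V_i|\rceil$ \emph{buffers}. We require all buffers to be at distance at least four from each other, from $W$, and from the crossing edges. This can be done greedily, since a buffer excludes at most $2\Delta^3$ vertices, all in its own row, and cluster sizes differ by a factor of at most $20$. The other vertices of $H$ are \emph{ordinary}. There are at most $|P_i|-\mu|V_i|$ of them in $f^{-1}(i)$.

\emph{The algorithm.} We process the ordinary vertices one by one, beginning with the neighbourhoods of the buffers, each of which is processed consecutively. Each ordinary vertex receives at most $t+4$ \emph{positions}, which form its list.

At any time, let $C(y)$ be the set of vertices adjacent in $D$ to all positions given so far to neighbours of $y$. The \emph{tracked sets} of $y$ are $P_{f(y)}$, $Q_{f(y)}$, $Z_{f(y)}$ and, if $y\in W$, also $T_y$. A vertex of $C(x)\cap V_{f(x)}$ is \emph{safe} for $x$ if it is adjacent to at least a $d$-fraction of $A\cap C(y)$, for every neighbour $y$ of $x$ and every tracked set $A$ of $y$. We only choose safe positions, so throughout
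\begin{equation}\label{eq:tracked}
|A\cap C(y)|\ge\alpha|A|\quad\text{for every tracked set $A$ of $y$.}
\end{equation}
Consequently all but $4\Delta\eps|V_{f(x)}|$ vertices of $C(x)\cap V_{f(x)}$ are safe.

We process $x\in f^{-1}(i)$ as follows. If $P_i$ contains at least $\theta|V_i|$ safe vertices not used before, we choose one uniformly as the \emph{primary} position of $x$. Otherwise $x$ has no primary position. We then choose $t+3$ \emph{spare} positions in turn, each uniformly among the currently safe vertices of $Q_i$, allowing repetitions. By \eqref{eq:tracked} there are always at least $\theta|V_i|$ of these.

At the end, for each buffer $x$ we put each vertex of $C(x)$ into its list independently with probability $\pi=\log^2n/n$. Each position takes any given value with conditional probability $O(1/n)$, so \ref{L1} holds. Properties \ref{L2} and \ref{L3} follow from the construction and \eqref{eq:tracked}.

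\emph{Likely properties.} We show that a.a.s.\ the following hold at the end, for every $i$.
\begin{enumerate}[label=\rm(\roman*)]
\item\label{a} For each $A\subseteq V_i$ with $|A|\ge\rho|V_i|$, all but $\rho|V_i|$ vertices $y\in f^{-1}(i)$ satisfy $|A\cap C(y)|\ge\alpha|A|$.
\item\label{b} For $1\le s\le2\rho|V_i|$, any $s$ ordinary vertices of $f^{-1}(i)$ have at least $(t+1)s$ distinct spare positions between them.
\item\label{c} Every vertex that fits $i$ lies in $C(x)$ for at least $\theta|V_i|$ buffers $x\in X_i$.
\end{enumerate}

For \ref{a}, fix $A$. At most $2h|V_i|$ positions are chosen for neighbours of $f^{-1}(i)$. Call such a choice \emph{harmful} if it multiplies $|A\cap C(y)|$ by a factor less than $d$, for some $y\in f^{-1}(i)$ with $|A\cap C(y)|\ge\eps|V_i|$. Each choice is harmful with conditional probability at most $\Delta\eps/\theta$. Failure of \ref{a} requires $\rho|V_i|/\Delta$ harmful choices, which has probability at most $2^{2h|V_i|}(\Delta\eps/\theta)^{\rho|V_i|/\Delta}\le4^{-|V_i|}$. Now sum over $A$.

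The probability that \ref{b} fails for a given $s$ is at most
\[\binom{2|V_i|}s\binom{|V_i|}{(t+1)s}\Big(\frac{(t+1)s}{\theta|V_i|}\Big)^{(t+3)s}\le\Big(\frac{c\,s}{|V_i|}\Big)^s,\]
where $c$ depends only on $t$ and $\theta$. As $\rho$ is small, the sum over $s$ is $o(1)$.

For \ref{c}, let $v$ fit $i$ and let $x\in X_i$. When we begin to process $N(x)$, each $y\in N(x)$ has $C(y)=V(D)$ and $f(y)\sim i$. Call a position for $y\in N(x)$ \emph{lucky} if it lies in $N_D(v)$ and, for each $y'\in N(x)\cap N(y)$, is adjacent to at least a $d$-fraction of both $N_D(v,P_{f(y')})\cap C(y')$ and $N_D(v,Q_{f(y')})\cap C(y')$. As long as all positions for $N(x)$ have been lucky, these sets have relative size at least $\alpha$ in $P_{f(y')}$ and $Q_{f(y')}$. At this stage at most $140k\Delta\mu|V_j|\le\alpha|P_j|/4$ vertices of any $P_j$ have been used. Hence the next position exists, and is lucky with conditional probability at least $\alpha/2$. So $v\in C(x)$ with probability at least $(\alpha/2)^h$, whatever happened for earlier buffers. Chernoff's inequality and a union bound over $v$ give \ref{c}.

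Given \ref{a} and \ref{c}, the lists of the buffers a.a.s.\ have the following properties.
\begin{enumerate}[label=\rm(\roman*),start=4]
\item\label{d} For all $A\subseteq X_i$ and $A'\subseteq V(D)$ we have $e_\cL(A,A')\le2\pi|A||A'|+3(|A|+|A'|)\log n$.
\item\label{e} The list of each $x\in X_i$ contains at least $\pi\theta|V_i|/2$ vertices of $Z_i$. Each vertex that fits $i$ is in the lists of at least $\pi\theta|V_i|/2$ members of $X_i$.
\item\label{f} For all $A\subseteq X_i$ and $A'\subseteq V_i$ of size at least $2\rho|V_i|$ we have $e_\cL(A,A')>n$.
\end{enumerate}
Here \ref{d} follows from \eqref{eq:tail} and a union bound. The other two follow from Chernoff's inequality, using \eqref{eq:tracked} and \ref{c} for \ref{e}, and noting that by \ref{a} the expectation in \ref{f} is $\Omega(n\log^2n)$.

\emph{The matching.} Assume \ref{a}--\ref{f}, and let $\cK$, $W'$ and $P'$ be as in \ref{L4}. Note that $|P'|\le|W'|\le\xi n$. Applying \ref{a} to the unused part of $P_i$, which has size at least $\mu|V_i|$, shows that all but $\rho|V_i|$ ordinary vertices of $f^{-1}(i)$ have a primary position. Match each ordinary vertex outside $W'$ to its primary position, provided that this exists, is not in $P'$, and does not give a pair of $\cK$. At most $2\rho|V_i|$ ordinary vertices of $f^{-1}(i)\setminus W'$ remain. By \ref{b} and Hall's theorem they can be matched to distinct spare positions avoiding $\cK$.

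Let $M_i$ be the unmatched part of $V_i\setminus P'$. It contains $Z_i$ and at least half of $Q_i$. Also $|M_i|=|X_i|\pm3\xi n$ and $\sum_i|M_i|=\sum_i|X_i|$.

Write $i\to j$ if $i$ is adjacent in $R$ to every $j'\sim j$. In this case all but $2k\eps|V_i|$ vertices of $V_i$ fit $j$. This digraph is strongly connected. Indeed, $(\ell,c)\to(\ell\pm1,c)$, and since $\delta(R)>(k-1)r$, each $i$ is adjacent to the whole of some row. We can therefore route the total surplus, which is at most $3kr\xi n$, along directed paths. Each use of an arc $i\to j$ moves a new vertex of $M_i\cap Q_i$ that fits $j$ to $M_j$. Afterwards $|M_i|=|X_i|$ and $Z_i\subseteq M_i$, every vertex of $M_i$ fits $i$, and $|M_i\setminus V_i|\le\rho|V_i|$.

Suppose that $\cL\setminus\cK$ has no perfect matching between $X_i$ and $M_i$. By Hall's theorem there are $A\subseteq X_i$ and $A'\subseteq M_i$ with $|A|+|A'|>|X_i|$ such that all pairs of $\cL$ between them lie in $\cK$. By \ref{f}, one of the two sets has size $s<3\rho|V_i|$. The complement of the other has fewer than $s$ vertices, so \ref{d} and \ref{e} give
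\[(\pi\theta|V_i|/2-t)s\le2\pi s^2+6s\log n.\]
This is impossible, because $\rho$ is much smaller than $\theta$.
\end{proof}

\section{The conflict lemma}\label{sec:conflict}

\begin{proof}[Proof of Lemma~\ref{lem:conflict}]
We first check that any union $B$ of sets $B_u$ is closed. It suffices to consider connected sets $S$ disjoint from $B$ which are adjacent to $m\ge2$ of these $B_u$. Such a set has at least $m(L/2-1)\ge m\Delta K$ vertices. Hence $e_H(S)+e_H(S,B)\le(\Delta|S|+m\Delta K)/2\le\lambda_0|S|$.

Put $e=|Y|$. We begin by bounding the total weight of all $Y$-conflicts. There are at most $4^e$ choices for the set $A\subseteq V(Y)$ covered by gadget options, and each vertex of $A$ is the image of a rim vertex. Choose the gadget options in turn, each covering the first vertex of $A$ not yet covered. By \ref{W}, each step contributes a factor of at most $|U|K\omega/n\le K\omega$.

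Next choose the point options, for one component of $Y$ at a time. Suppose the component has $e'$ edges and $s$ vertices outside $A$.
\begin{itemize}
\item If it meets $A$, there are at most $\Delta^s$ choices for the preimages of these vertices. If there is any choice at all, then $e'\le\lambda_0s$ by the first paragraph. The component contributes at most $(\Delta\omega/n)^s\le(\Delta\omega)^sq_0^{e'}$.
\item If it avoids $A$, there are at most $n\Delta^s$ choices. By Lemma~\ref{lem:edges}(a) we have $n^{-s}\le q_0^{e'}/(q_0n^2)$. Since $q_0n\ge1$, it again contributes at most $(\Delta\omega)^sq_0^{e'}$.
\end{itemize}
The total weight is therefore at most $4^e(K\Delta\omega)^{2e}q_0^e\le(\omega^3q_0)^e$. If $e\ge2/\eta$, then $\omega^e\ge n^2$ and we are done.

So let $e<2/\eta$. It suffices to show that prescribing a site improves the bound $4^e(K\Delta\omega)^{2e}q_0^e$ by a factor $O(\omega/(q_0n^2))$. Suppose first that the site is a vertex mapped into a component which avoids $A$. Then the factor $n$ for that component becomes $O(1)$, which gives the required gain.

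Otherwise the conflict uses a set $B_u$ within distance $e$ of the site. As $L>2e$, this set is determined by the site, and we choose its option first. If the option covers at least two vertices of $A$, then by \ref{W} it contributes only $O(\omega/(q_0n^2))$. If it covers exactly one, it contributes $O(\omega/n)$. In that case the component of this vertex contains no other vertex of $A$, and Lemma~\ref{lem:edges}(a) gives $n^{-s}\le q_0^{e'}/(q_0n)$. Together these again give the required gain.
\end{proof}

\section{The bandwidth theorem in random graphs}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $k=1$ is trivial, so let $k\ge2$. We choose constants in the following order. Take $d$ from Lemma~\ref{lem:G}, and $\alpha,\mu$ from Lemma~\ref{lem:list} with input $d/4$. Let $\eps_1$ be small enough for Lemmas~\ref{lem:clique} and~\ref{lem:count} with input $d/2$, and put $\eps'=\alpha\eps_1/(4K)$. Take $\zeta$ from Lemma~\ref{lem:subpair} with input $k,d,\eps'$. Choose $\eps$ sufficiently small; in particular, $2\eps$ should suit Lemma~\ref{lem:list} with input $\zeta/4$. Lemma~\ref{lem:G} now returns $r_1$ and $C_0$. Finally choose $\xi$ and then $\beta$ sufficiently small, and $C$ sufficiently large. We prove the theorem with $\beta/3$ in place of $\beta$.

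Put $\pi=\omega^{-25}$ and $p_0=\pi p$. Suppose that $\Gamma$ satisfies Corollary~\ref{cor:marginals} and Lemmas~\ref{lem:clique}, \ref{lem:G}, \ref{lem:count} and~\ref{lem:model}, with $c$ sufficiently small in terms of $\alpha,\zeta,d$ and $r_1$. Let $\Gamma_0$ contain each edge of $\Gamma$ independently with probability $\pi$. Then $\Gamma_0$ is distributed as $G(n,p_0)$. So a.a.s.\ $\Gamma$ is such that $\Gamma_0$ satisfies Corollary~\ref{cor:marginals}, with $p_0$ in place of $p$, with conditional probability at least $1/2$. We assume this too.

Let $G$ be as in the theorem, and suppose that it does not contain some $H\in\cH(n,\Delta,k,\beta/3,Cp^{-2})$. Apply Lemma~\ref{lem:G} to $G$, and let $D$ be given by Lemma~\ref{lem:model}.

\medskip\noindent\textbf{Step 1: assigning $H$ to the clusters.}
We proceed as in~\cite{ABET}. Some interval of length at most $\beta n/3$ in the bandwidth labelling contains at least $\beta Cp^{-2}/4$ vertices in no triangle. Relabel the vertices by their distance in the labelling from the start of this interval. The new labelling has bandwidth at most $\beta n$, and the interval lies among its first $\beta n$ vertices. Fix a proper $k$-colouring $\sigma$, and apply Lemma~\ref{lem:H} with $\xi/2$ and with integers $m_i=|V_i|+o(n)$ to obtain $f$.

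As $C$ is large, we can choose in the interval $r|V_0|$ vertices in no triangle, pairwise at distance at least $3(L+r)$. Reserve $|V_0|$ of them for each row. If $x$ is reserved for row $\ell$ and $z$ is at distance $m\le L+\ell-1$ from $x$, then $z$ is among the first $\sqrt\beta n$ vertices. We change its value from $(1,\sigma(z))$ to
\[f(z)=\big(\min(\ell,\ell+L-m),\sigma(z)\big).\]
This affects $o(n)$ vertices, and $f$ remains a homomorphism. Now the ball of radius $L$ around each reserved vertex is mapped to its row.

\medskip\noindent\textbf{Step 2: dense pairs at every vertex.}
For each $v\notin V_0$ there is a row $\ell(v)$ such that $\deg_G(v,V_j)\ge2dp|V_j|$ for all $j$ in this row. Indeed, otherwise \ref{G1} and \ref{G4} would give
\[\deg_G(v)\le|V_0|+2dpn+(1+\eps)p\big(\tfrac{k-1}kn+r\big)<\delta(G),\]
since $|V_0|=o(pn)$.

Put each vertex of $V_i$ independently into $P_i$, $Q_i$ or $Z_i$ with probabilities $1-2\mu$, $\mu$ and $\mu$, and let $P=\bigcup_iP_i$. By Chernoff's inequality we can fix an outcome with the following properties. All parts have $(1+o(1))$ times their expected size. Every vertex has at least $pn/4$ $G$-neighbours in $P$. Whenever $\deg_G(v,V_j)\ge2dp|V_j|$, we have $\deg_G(v,P_j)\ge dp|V_j|$ and $\deg_G(v,Q_j)\ge dp|Q_j|$.

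For $u\notin V_0$ and $j$ in row $\ell(u)$, put $S_{u,j}=N_G(u,P_j)$ and $T_{u,j}=P_j$. For $u\in V_0$, there is a set $A$ of at least $pn/(4r)$ vertices $v\in N_G(u,P)$ with the same row $\ell(v)$. Call this row $\ell(u)$. Apply Lemma~\ref{lem:subpair} to $A$ and the sets $P_j$ of this row, and put $S_{u,j}=S$ and $T_{u,j}=T_j$.

In both cases $S_{u,j}\subseteq N_G(u,P)$ has size $\Omega(pn)$, and $T_{u,j}\subseteq P_j$ has size at least $\zeta|V_j|/2$. By this construction, \ref{G2} and \ref{G3}, the following pairs are $(\eps',dp/2)$-dense in $G$ for all $j\sim j'$ in row $\ell(u)$:
\begin{equation}\label{eq:pairs}
(T_{u,j},T_{u,j'}),\qquad(S_{u,j},T_{u,j'}),\qquad\text{and, if }u\notin V_0,\quad(S_{u,j},S_{u,j'}).
\end{equation}

\medskip\noindent\textbf{Step 3: the graph $G_0$.}
A \emph{request} at a vertex $u$ consists of:
\begin{itemize}
\item a graph $B$ with $v(B)\le K$, $\Delta(B)\le\Delta$ and an admissible root, which lies in no triangle if $u\in V_0$;
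\item a proper colouring $f'$ of $B$ by the elements of row $\ell(u)$;
\item for each outer vertex $a$, a set of at most $\Delta(t+4)$ vertices whose common $D$-neighbourhood $T'_a$ in $T_{u,f'(a)}$ has relative size at least $\alpha/2$.
\end{itemize}
An \emph{answer} is an embedding of $B$ into $G$ sending the root to $u$, each inner $a$ into $S_{u,f'(a)}$, and each outer $a$ into $T'_a$. There are $n^{O(1)}$ requests.

Given a request, choose disjoint subsets of its target sets, of relative size at least $1/(2K)$ and avoiding $u$. This can be done greedily, smallest set first. By \eqref{eq:pairs} and Lemma~\ref{lem:count}, the request has $\Omega(n^{v(B)-1}p^{e(B)})$ answers.

Two answers which share an edge share a vertex other than $u$. By Corollary~\ref{cor:marginals}, this happens for a proportion $O(\omega/(pn))$ of all pairs of answers. Janson's lower tail inequality now shows that
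\begin{equation}\label{eq:answers}
\text{every request has $\Omega\big(n^{v(B)-1}p_0^{e(B)}\big)$ answers in $G\cap\Gamma_0$},
\end{equation}
except with probability $n^{O(1)}\exp(-\Omega(\pi^{\Delta K}pn/\omega))=o(1)$.

If $k>\Delta$ we also prepare cliques. For $u\notin V_0$, repeated use of \eqref{eq:pairs} and Lemma~\ref{lem:clique} gives $\Omega(pn)$ disjoint copies of $K_\Delta$ in $G[N_G(u,P)]$. Keep each independently with probability $\pi$. Together with $u$, a kept copy forms a \emph{$u$-clique}. Let $G_0\subseteq G$ be the union of $G\cap\Gamma_0$ and all $u$-cliques. Let $N_u$ consist of $N_{\Gamma_0}(u)$ and the vertices other than $u$ in $u$-cliques.

Fix an outcome in which \eqref{eq:answers} holds, $\Gamma_0$ satisfies Corollary~\ref{cor:marginals}, each $u\notin V_0$ has $\Omega(p_0n)$ $u$-cliques if $k>\Delta$, and
\begin{equation}\label{eq:Nu}
|N_u|\le5p_0n\quad\text{and}\quad|N_u\cap N_{u'}|\le9p_0^2n\qquad\text{for all }u\ne u'.
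\end{equation}
The bounds \eqref{eq:Nu} hold a.a.s.\ by McDiarmid's inequality. Indeed, the two quantities have means at most $4p_0n$ and $8p_0^2n$, and depend on $O(pn)$ and $O(p^2n)$ trials, each of effect at most $\Delta$. We have $e(G_0)=O(p_0n^2)\le\omega^{-24}pn^2$, so \ref{D2} provides a family $\cY$.

\medskip\noindent\textbf{Step 4: the set $U$ and its gadgets.}
Recall that $q=2\omega^4q_0$. Call a vertex $v$ \emph{heavy} if
\[\sum_{Y\in\cY:\ v\in V(Y)}(q/2)^{|Y|}>\frac{q_0n}{2\omega}.\]
Since $|V(Y)|\le2^{|Y|}$, there are at most $4\omega^{-9}n$ heavy vertices. Call $v\in V_i$ \emph{deficient} if $\deg_D(v,P_j)<d|P_j|/3$ or $\deg_D(v,Q_j)<d|Q_j|/3$ for some $j\sim i$. Apply \ref{D1} with $A'=P_j$ or $A'=Q_j$, and with $A$ the set of vertices of $V_i$ violating the corresponding bound. By Step~2 and \ref{G2}, this shows that $O(\omega^{-9}n)$ vertices are deficient.

Let $U$ consist of $V_0$ and all heavy or deficient vertices, so that $|U|\le\omega^{-8}n$. For nonempty $U'\subseteq U$, the Cauchy--Schwarz inequality and \eqref{eq:Nu} give
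\[\Big(\sum_{u\in U'}|N_u\cap U'|\Big)^2\le|U'|\sum_{u,u'\in U'}|N_u\cap N_{u'}|\le16|U'|^2\omega^{-8}p_0^2n^2.\]
We can thus order $U$ so that each $N_u$ contains at most $4\omega^{-4}p_0n$ vertices preceding $u$.

For each $u\in U$ we choose a root $x_u\in V(H)$ whose ball of radius $L$ is mapped to row $\ell(u)$, keeping the roots pairwise at distance at least $3L$. For $u\in V_0$ we take a reserved vertex, which is admissible by Lemma~\ref{lem:root}(a). For the other $u$ we choose greedily, using Lemma~\ref{lem:root}(b), a vertex which is admissible or lies in a $K_{\Delta+1}$. This is possible because each row receives at least $n/(5r)$ vertices of $H$, and fewer than $n/(10r)$ vertices are within distance $4L$ of a crossing edge or an earlier root.

If $x_u$ lies in a $K_{\Delta+1}$, let $B_u$ be this component of $H$. Otherwise take $B_u$ from Lemma~\ref{lem:root}(c). These sets are closed, are pairwise at distance at least $L$, and $f$ maps $B_u$ to row $\ell(u)$.

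By \ref{G2} and \ref{D1}, the pairs $(V_i,V_j)$ with $ij\in E(R)$ are $(\eps,d/3)$-dense in $D$. So Lemma~\ref{lem:list} applies to $D-U$, with parameters $d/4$, $\zeta/4$ and $2\eps$. We use $W=\bigcup_uB_u$, and $T_y=T_{u,f(y)}\setminus U$ for $y\in B_u$. Let $\cL$ be the resulting random set.

Given $\cL$, we sample $2t$ gadgets for each $u\in U$, independently and in the order of $U$. If $B_u$ spans $K_{\Delta+1}$, a sample maps $B_u$ onto a uniformly random $u$-clique, with $x_u\mapsto u$. Otherwise $H[B_u]$ and $f$, together with the lists of the neighbours of each outer vertex, form a request at $u$ by \ref{L3}. In this case a sample is a uniformly random answer in $G\cap\Gamma_0$.

By \eqref{eq:answers} and Corollary~\ref{cor:marginals}, every sample has the following properties. Each inner vertex is mapped into $N_u$, and takes any given value with probability at most $\omega/(p_0n)$. Each outer vertex takes any given value with probability at most $\omega/n$.

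Say that a sample \emph{occupies} the images of its non-root vertices. A sample for $u$ is \emph{blocked} if it occupies a vertex of $U$ preceding $u$, or a vertex occupied by an earlier sample. By \eqref{eq:Nu}, a sample for $u'\ne u$ occupies a vertex of $N_u$ with probability $O(\omega p_0)$. So by Chernoff's inequality, a.a.s.\ only $O(\omega^{-7}p_0n)$ vertices of each $N_u$ are ever occupied. As long as this bound holds, each sample is blocked with conditional probability $O(\omega^{-3})\le1/\omega$. Since $\omega^{-t}=n^{-2}$, a.a.s.\ fewer than $t$ samples are blocked for each $u$.

\medskip\noindent\textbf{Step 5: discarding conflicts.}
We regard the pairs in $\cL$ as point options. If $B_u$ spans $K_{\Delta+1}$, its rim is empty, so its samples lie in no conflict and we ignore them in this step. For every other $u$, the gadget options are the embeddings of $H[B_u]$ into $\Gamma_0$ with $x_u\mapsto u$. Each has weight $C'/(n^{|B_u|-1}p_0^{e_H(B_u)})$, where $C'$ is a large constant. Corollary~\ref{cor:marginals} gives \ref{W}.

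Let $\cO$ consist of $\cL$ and the sampled gadget options. By \ref{L1} and \eqref{eq:answers}, the probability that $\cO$ contains a given set of options is at most the product of their weights. A \emph{conflict} is a $Y$-conflict for some $Y\in\cY$. By Lemma~\ref{lem:conflict}, the conflicts using a given site have total weight at most
\[\frac1{q_0n^2}\sum_{Y\in\cY}(q/2)^{|Y|}\le\frac1\omega.\]
For $v\notin U$, the conflicts containing a point option with image $v$ have total weight at most
\[\frac{2n}{q_0n^2}\sum_{Y\in\cY:\ v\in V(Y)}(q/2)^{|Y|}\le\frac1\omega.\]
In either case, $\cO$ contains $t$ pairwise disjoint such conflicts with probability at most $\omega^{-t}=n^{-2}$. Also, the expected number of options that lie in conflicts contained in $\cO$ is at most $2n/\omega$.

Take a maximal family of pairwise disjoint conflicts in $\cO$, and discard all their options. No conflict survives. A.a.s.\ fewer than $t$ gadget options are discarded for each $u$, and the set $\cK$ of discarded point options has maximum degree less than $t$ and size $o(n)$. Fix an outcome in which this holds, along with \ref{L4} and the conclusion of Step~4.

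\medskip\noindent\textbf{Step 6: the embedding.}
Each $u\in U$ has a sample that is neither blocked nor discarded. Indeed, more than $t$ of its samples are unblocked, and these are distinct unless $B_u=\{x_u\}$, in which case none is discarded.

Go through $U$ in order, and select such a sample for $u$ unless $u$ is covered by a sample selected earlier. The selected samples have disjoint images. The union of these images is $U\cup P'$ for some $P'\subseteq P\setminus U$. Let $W'$ be the union of their domains. By \ref{L4}, the selected samples extend by pairs of $\cL\setminus\cK$ to a bijection $\psi\colon V(H)\to[n]$.

This bijection embeds $H$ into $D$. Edges inside a selected $B_u$ are mapped into $G_0\subseteq D$. Edges avoiding $W'$ are mapped into $D$ by \ref{L2}. An edge leaving a selected $B_u$ does so from an outer vertex $a$, and by the definition of the request, $\psi(a)$ is adjacent in $D$ to the whole list of the other end.

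By \ref{D2}, the copy $\psi(H)$ contains some $Y\in\cY$ disjoint from $E(G_0)$. No edge of $Y$ comes from inside a selected $B_u$. Hence the options of $\psi$ whose images meet $V(Y)$ form a $Y$-conflict. None of them was discarded, which contradicts Step~5.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

\subsection{Optimality of Theorem~\ref{thm:main}}
It remains to prove the lower bounds.

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
In case (a) let $J=K_{\Delta+1}$ and $m=\lceil Cp^{-2}\rceil$. In case (b) let $J=K^-_{\Delta+1}$ and $m=\lceil cpn\rceil$. Fix a set $X$ of $m=o(n)$ vertices. Delete from $\Gamma$ all edges inside $X$, and all edges disjoint from $X$ which lie in a copy of $J$ meeting $X$. As $J$ is not bipartite, no remaining copy of $J$ meets $X$.

A.a.s.\ all degrees in $\Gamma$ are $(1+o(1))pn$, and each vertex of $X$ loses $o(pn)$ edges. A vertex $w\notin X$ loses at most $\Delta$ edges for each copy of $J$ which contains $w$ and meets $X$. We count these copies by Lemma~\ref{lem:ext}, with $S$ a single vertex mapped to $w$ and one other vertex restricted to $X$. Note that
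\[\tbinom{\Delta+1}2-\tbinom j2=\tfrac12(\Delta+1-j)(\Delta+j).\]

In case (a) put $z=(np^{(\Delta+3)/2})^{\Delta-2}$, which is at most $c$ if $c\le1$. Then $\ex(S)\le2Czpn$. We also have $\ex(S')\le zp^2n$ if $|S'|=2$, and $\ex(S')\le1$ if $|S'|\ge3$. In case (b), $np^{(\Delta+2)/2}$ is constant. So $\ex(S)\le C^{(\Delta+2)(\Delta-1)/2}m$, and $\ex(S')=O(1/p)$ if $|S'|\ge2$.

In both cases the terms with $|S'|\ge2$ are polynomially smaller than $pn$. Hence, if $c$ is small, a.a.s.\ every $w\notin X$ loses at most $\gamma pn/2$ edges.
\end{proof}

Let $k>\Delta$ and $\gamma<1/k$. For any $\beta$ and $C$, the family $\cH(n,\Delta,k,\beta,Cp^{-2})$ contains a disjoint union of copies of $K_{\Delta+1}$ and $Cp^{-2}+O(1)$ isolated vertices. By part (a), applied with $2C$ and $1/k-\gamma$, the conclusion of Theorem~\ref{thm:main} therefore fails for $n^{-1/2}\ll p\le cn^{-2/(\Delta+3)}$.

We do not claim optimality for $k\le\Delta$, where $H$ cannot contain $K_{\Delta+1}$. It would be interesting to find the right exponent for bipartite $H$.

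\subsection{Smaller probabilities}
It is conjectured in~\cite[Section~11.2]{ABET} that Theorem~\ref{thm:ABET} holds for $p\ge Cn^{-2/(\Delta+2)}$, provided that in addition $Cp^{-(\Delta+2)(\Delta-1)/2}n^{2-\Delta}$ vertices of $H$ lie in no $K_{\Delta+1}$. This is false for $\Delta\ge5$ and $k\ge\Delta$.

To see this, we may assume $C\ge1$. Take $p=Cn^{-2/(\Delta+2)}$, and let $H$ consist of disjoint copies of $K^-_{\Delta+1}$ and $Cp^{-2}+O(1)$ isolated vertices. Then $H$ satisfies the hypotheses of the conjecture. But $p^{-2}=o(pn)$ for $\Delta\ge5$, so the subgraph given by Proposition~\ref{prop:lower}(b) does not contain $H$. It remains open which conditions on $H$ are the right ones between $n^{-2/(\Delta+2)}$ and $n^{-2/(\Delta+3)}$.

\end{document}
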